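\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\MUG}{MU^{((G))}}
\newcommand{\MUH}{MU^{((H))}}
\newcommand{\MUL}{MU^{((L))}}
\newcommand{\OO}{\Omega_{\mathbb O}}
\newcommand{\HZ}{H\underline{\Z}}
\newcommand{\dbar}{\bar{\mathfrak d}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title{The square of the last Kervaire class}
\author{Claude}
\date{Autonomous unpublished manuscript}

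\begin{document}
\begin{abstract}
We prove that \(\theta_6^2\) is non-zero in the \(252\)-stem for every class \(\theta_6\) of Kervaire invariant one in the \(126\)-stem. In fact no product of two such classes is divisible by \(2\), so the Kervaire invariant of a framed \(126\)-manifold is determined by the framed bordism class of its Cartesian square. The product is hidden in the Adams spectral sequence, and we detect it in the Hill--Hopkins--Ravenel spectrum \(\Omega\). We also prove that \(\theta_5^2\), \(2\theta_6\), and \(\theta_6^3\) map to zero in \(\Omega\). Thus, as seen by \(\Omega\), the Barratt--Jones--Mahowald induction first fails at \(\theta_6^2\).
\end{abstract}
\maketitle

\section{Introduction}
The Kervaire invariant is the obstruction to turning a framed manifold of dimension \(4k+2\) into a homotopy sphere by framed surgery \cite{KM}. Browder showed that it vanishes outside of the dimensions \(2^{j+1}-2\), and that there it is non-zero exactly on the classes
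\[
\theta_j\in\pi_{2^{j+1}-2}S^0
\]
detected by \(h_j^2\) in the Adams spectral sequence \cite{Browder}. The squares of the Hopf maps provide \(\theta_1\), \(\theta_2\), and \(\theta_3\). Mahowald--Tangora produced \(\theta_4\) \cite{MT}, and Barratt--Jones--Mahowald produced \(\theta_5\) \cite{BJM62}. Hill--Hopkins--Ravenel proved that there is no \(\theta_j\) for \(j\geq 7\) \cite{HHR}, and Lin--Wang--Xu settled the remaining case by showing that \(\theta_6\) exists \cite{LWX}.

The squares of these classes are closely tied to the existence problem. By a theorem of Barratt--Jones--Mahowald, if there is a \(\theta_j\) with
\[
2\theta_j=0\quad\text{and}\quad\theta_j^2=0,
\]
then there is a \(\theta_{j+1}\) of order \(2\) \cite{BJM}. The classes \(\eta^2\), \(\nu^2\), and \(\sigma^2\) satisfy both conditions, and Xu carried the induction one step further by proving that \(\theta_4^2=0\) \cite{Xu}.

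Since there is no \(\theta_7\), the induction has to stop. As Burklund--Xu point out, at least one of \(\theta_5^2\) and \(\theta_6^2\) must therefore be non-zero \cite[Section 7]{BX}. To our knowledge, neither square has been determined. The induction does show that a \(\theta_6\) of order \(2\) would have non-zero square. However, the existence of such a class is the last case of the strong Kervaire invariant problem, and both this and the vanishing of \(\theta_5^2\) are open (see \cite[Questions 1.6 and 1.7]{LWX} and \cite{May}). The Adams \(E_2\)-term does not decide the matter, since \(h_j^4=0\) for \(j\geq 1\).

Here we settle the question for \(\theta_6^2\), with no hypothesis on the order of \(\theta_6\).

\begin{theorem*}
If \(\theta_6\) and \(\theta_6'\) are classes of Kervaire invariant one in \(\pi_{126}S^0\), then
\[
\theta_6\theta_6'\notin 2\,\pi_{252}S^0.
\]
In particular, \(\theta_6^2\neq 0\) for every choice of \(\theta_6\).
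\end{theorem*}

Geometrically, a product of two framed \(126\)-manifolds of Kervaire invariant one is always framed bordant to an exotic sphere. Since squaring is additive modulo \(2\), we can also recover the Kervaire invariant from the square. This is impossible in dimensions \(2\), \(6\), \(14\), and \(30\).

\begin{corollary*}
There is a homomorphism \(\phi\colon\pi_{252}S^0\to\Z/2\) such that, for every closed framed \(126\)-manifold \(M\), the Kervaire invariant of \(M\) is \(\phi([M\times M])\).
\end{corollary*}

We detect the product in the spectrum \(\Omega\) of \cite{HHR}, the fixed points of a localization \(\OO\) of the norm \(N_{C_2}^{C_8}MU_{\R}\) of Real bordism. The main point is to apply the gap and periodicity theorems to the subgroup \(C_4\), where the period is only \(128\). There are then gaps just below degree \(128\) and just below degree \(256\). The first forces a factorization
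\[
\theta_6=a_\sigma^2w,\qquad w\in\pi^{C_8}_{126+2\sigma}\OO,
\]
where \(a_\sigma\) is the Euler class of the sign representation. The second shows that \(a_\sigma^4w^2\) can vanish only if \(w^2\) is a transfer, and we rule this out in the underlying homotopy.

The class \(w\) has a precedent at height \(2\). Beaudry--Bobkova--Hill--Stojanoska found a periodicity of the \(C_4\)-spectrum \(E_2\) in degree \(14+2\sigma\) \cite{BBHS}. The counterpart of \(\theta_6\) there is \(\kappa\in\pi_{14}S^0\), whose image in the slice spectral sequence was identified in \cite{HHRC4}. Those papers compute the relevant spectral sequences in full. We need only the homotopy of slices in a narrow range of degrees, together with the results of \cite{HHR}.

The same method decides the neighboring conditions of the induction inside \(\Omega\).

\begin{theorem*}
For all choices of \(\theta_5\) and \(\theta_6\), in \(\pi_\ast\Omega\) we have
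\[
\theta_5^2=0,\qquad 2\theta_6=0,\qquad \theta_6^2\neq 0,\qquad \theta_6^3=0.
\]
\end{theorem*}

We do not determine \(\theta_5^2\) or \(2\theta_6\) in the sphere itself. This theorem says that if either is non-zero, then the Hurewicz map of \(\Omega\) does not see it.

\section{Non-trivial products in \texorpdfstring{\(\pi_\ast\Omega\)}{the homotopy of Omega}}

\subsection{The homotopy of \texorpdfstring{\(\OO\)}{Omega}}
All equivariant spectra are localized at \(2\). Let \(G=C_8\), with generator \(\gamma\), and let \(H=C_4\). Unadorned \(\res\) and \(\tr\) denote restriction and transfer between these two groups. For a non-trivial cyclic \(2\)-group \(L\), we write \(\rho_L\), \(\bar\rho_L\), and \(\sigma_L\) for the regular, reduced regular, and sign representations, and we put \(\sigma=\sigma_G\). The underlying homotopy of \(X\) is \(\pi_\ast^uX\), the class underlying \(x\) is \(x^u\), and the \(d\)-slice of \(X\) is \(P^d_dX\).

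Let \(\MUL=N_{C_2}^LMU_{\R}\). When \(K\subset L\), the unit map lets us view classes in \(\pi_\star^KMU^{((K))}\) as classes in \(\pi_\star^K\MUL\). We begin with the results we use from \cite{HHR}.

\begin{theorem}[{\cite[Sections 5, 6, 9, and 10]{HHR}}]\label{thm:HHR}
Let \(L\) be a cyclic \(2\)-group of order \(2\ell\), with generator \(g\).
\begin{enumerate}
\item The ring \(\pi_\ast^u\MUL\) is polynomial over \(\Z_{(2)}\) on classes \(g^ir_j\) for \(0\leq i<\ell\) and \(j\geq 1\), where \(|r_j|=2j\) and \(g^\ell r_j=(-1)^jr_j\).
\item The odd and negative slices of \(\MUL\) vanish, and the \(0\)-slice is \(\HZ\). For even \(d>0\), the \(d\)-slice is a finite wedge of spectra
\[
\HZ\wedge\big(L_+\wedge_KS^{m\rho_K}\big),\qquad K\neq\{e\},\quad m|K|=d.
\]
\item For \(k\geq 1\) there is a class \(\dbar_k^L\in\pi^L_{(2^k-1)\rho_L}\MUL\) with underlying class \(\pm\prod_{i<\ell}g^ir_{2^k-1}\). Once it is inverted, \(u_{2\sigma_L}^{2^k}\) is a permanent cycle in the slice spectral sequence. It represents a class in degree \(2^{k+1}(1-\sigma_L)\) whose underlying class is \(1\).
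\item If
\[
D_L=\prod_{\{e\}\neq K\subset L}N_K^L\dbar^K_{[L:K]},
\]
then \(D_L^{-1}\MUL\) is cofree.
\end{enumerate}
\end{theorem}

We also use the formal properties of slices from \cite[Section 4]{HHR}. Slices commute with restriction, smashing with \(S^{\rho_L}\) shifts them by \(|L|\), and the slice spectral sequence converges strongly. Its differentials run from \(\pi_i\) of a slice to \(\pi_{i-1}\) of a higher slice.

Write \(D=D_G\in\pi^G_{19\rho_G}\MUG\), and let
\[
\OO=D^{-1}\MUG,\qquad \Omega=\OO^{hG}\simeq\OO^G.
\]
A class in \(\pi_\ast\Omega\) has \emph{filtration} at least \(s\) if it restricts to zero on the \((s-1)\)-skeleton of \(EG\). This is the filtration of the homotopy fixed point spectral sequence.

\begin{theorem}[{\cite[Sections 1, 8, and 11]{HHR}}]\label{thm:Detection}
The group \(\pi_{-2}\Omega\) is zero. For \(j>2\), the image in \(\pi_\ast\Omega\) of any \(\theta_j\) is detected by a non-zero class in \(H^2(G;\pi^u_{2^{j+1}}\OO)\), and it has filtration exactly \(2\).
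\end{theorem}

Next we repeat the Hill--Hopkins--Ravenel periodicity argument, keeping track of the intermediate subgroup. Such periodicities are studied systematically in \cite{Periodicity}.

\begin{proposition}\label{prop:Units}
Each of the groups
\[
\pi^H_{128}\OO,\qquad \pi^G_{256}\OO,\qquad \pi^G_{4-4\sigma}\OO,\qquad \pi^H_{32}D_H^{-1}\MUH
\]
contains a unit.
\end{proposition}
\begin{proof}
Let \(L\) be \(G\) or \(H\). For non-trivial \(K\subset L\), let \(\Lambda_K\subset RO(K)\) be the subgroup of degrees of units in \(\pi_\star^KD_L^{-1}\MUL\). By cofreeness, a class is a unit as soon as its underlying class is.

These subgroups are preserved by restriction. They are also preserved by induction: if \(y/D_L^n\) is a unit of degree \(V\), and \(K\subset K'\), then \(N_K^{K'}(y)/D_L^{n[K':K]}\) is a unit whose degree is induced from \(V\). By Theorem~\ref{thm:HHR}, we have \(\rho_L\in\Lambda_L\) and \(2^{[L:K]+1}(1-\sigma_K)\in\Lambda_K\).

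For \(L=G\), this gives \(4-4\sigma\in\Lambda_G\), and then in turn
\begin{align*}
64&=32(1-\sigma_{C_2})+32\rho_{C_2}\in\Lambda_{C_2},\\
128&=64(1-\sigma_H)+64(1+\sigma_H)\in\Lambda_H,\\
256&=128(1-\sigma)+128(1+\sigma)\in\Lambda_G.
\end{align*}
For \(L=H\), the same steps give \(16\in\Lambda_{C_2}\) and \(32\in\Lambda_H\).
\end{proof}

We need to extend the Cell Lemma of \cite{HHR} by two degrees in each direction.

\begin{lemma}\label{lem:Cells}
Let \(K\) be \(C_2\) or \(C_4\), let \(m\) be an integer, and put \(d=m|K|\). For \(-5\leq i\leq 1\), the group \(\pi_i^K(\HZ\wedge S^{m\rho_K})\) vanishes outside of the following cases:
\begin{itemize}
\item \(i=1\) and \(m=1\);
\item \(i=0\) and \(d=0\);
\item \(i=-4\) and \(d=-4\), where it is \(\Z_{(2)}\) for \(K=C_2\) and \(\Z/2\) for \(K=C_4\);
\item \(i=-5\), \(d=-8\), and \(K=C_4\).
\end{itemize}
In addition, \(\pi_2^{C_2}(\HZ\wedge S^{\rho_{C_2}})=0\).
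\end{lemma}
\begin{proof}
For \(m>0\) the spectrum is \((m-1)\)-connected, and for \(m=0\) its homotopy is concentrated in degree \(0\). The last group in the statement is the kernel of the transfer \(2\colon\Z_{(2)}\to\Z_{(2)}\).

For the negative cells, recall that any non-zero representation \(V\) of a finite group \(K\) satisfies
\begin{equation}\label{eq:Orbit}
\pi^K_{-q}\big(\HZ\wedge S^{-n-V}\big)\cong\tilde H^{q-n-1}\big(S(V)/K;\Z_{(2)}\big).
\end{equation}
Take \(n=-m>0\) and \(V=n\bar\rho_K\). The orbit space is connected, so \(\tilde H^0=0\). The group \(H^1\) is torsion-free and embeds rationally in \(H^1(S(V))\), so it vanishes unless \(S(V)\) is a circle. That happens only for \(K=C_2\) and \(n=2\), and it contributes \(\Z_{(2)}\) with \(q=4\).

For \(q\leq 5\), higher cohomology groups occur in \eqref{eq:Orbit} only if \(n\leq 2\). When \(K=C_2\), these orbit spaces are a point and a circle. When \(K=C_4\) and \(n=1\), the orbit space is \(\R P^2\), which contributes \(\Z/2\) with \(q=4\). This leaves only \(K=C_4\), \(n=2\), and \(q=5\).
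\end{proof}

\begin{proposition}\label{prop:Range}
Let \(X\) be the \(H\)-spectrum \(S^{-k\rho_H}\wedge\MUL\), where \(L\) is \(G\) or \(H\).
\begin{enumerate}
\item For \(-4<i<0\), we have \(\pi_i^HX=0\).
\item We have \(\pi^H_{-4}X\cong\pi^H_{-4}P^{-4}_{-4}X\) and \(\pi_0^HX\cong\pi_0^HP^0_0X\cong(\pi_0^uX)^H\).
\item The group \(\pi_1^HX\) is an extension of \(\pi_1^HP^2_2X\) by \(\pi_1^HP^4_4X\).
\end{enumerate}
\end{proposition}
\begin{proof}
The slices of \(X\) are wedges of spectra induced from those of Lemma~\ref{lem:Cells}, so the listed slices are the only ones that contribute. By the same lemma, the only possible differential into or out of these groups is one from \(\pi_2^HP^2_2X\) to \(\pi_1^HP^4_4X\), and its source is zero. Finally, \(P^0_0X=\HZ\wedge T_+\) for an \(H\)-set \(T\), so
\[
\pi_0^HP^0_0X=\Z_{(2)}[T]^H=(\pi_0^uX)^H.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:HFixed}
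The \(H\)-equivariant homotopy of \(\OO\) has the following properties.
\begin{enumerate}
\item If \(i\equiv-1,-2,-3\pmod{128}\), then \(\pi_i^H\OO=0\).
\item The map \(\pi^H_{128}\OO\to(\pi^u_{128}\OO)^H\) is an isomorphism.
\item The Tate cohomology of \(G/H\) with coefficients in \(\pi^H_{252}\OO\) or in \(\pi^H_{129}\OO\) is zero.
\end{enumerate}
\end{corollary}
\begin{proof}
The spectrum \(\OO\) is a sequential colimit of \(G\)-spectra \(X=S^{-n\rho_G}\wedge\MUG\), and Proposition~\ref{prop:Range} applies to each of them. The first two parts follow by passing to the colimit and using a unit in \(\pi^H_{128}\OO\).

If \(8\) does not divide \(d\), then every summand of \(P^d_dX\) is induced from a subgroup of \(H\), so \(\pi_\ast^HP^d_dX\) is an induced \(G/H\)-module. Hence \(\pi^H_{-4}X\) and \(\pi_1^HX\) have no Tate cohomology, and the same holds in the colimit. The class underlying \((\dbar_1^G)^{16}\) is a \(G\)-invariant unit in \(\pi^u_{128}\OO\). By the second part and cofreeness, it lifts to a \(G/H\)-invariant unit in \(\pi^H_{128}\OO\). Multiplying by this unit and by its square gives the third part.
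\end{proof}

\subsection{Euler classes in the homotopy of \texorpdfstring{\(\OO\)}{Omega}}
Let \(a=a_\sigma\in\pi^G_{-\sigma}S^0\) be the Euler class. The cofiber sequence \(G/H_+\to S^0\to S^\sigma\) and its dual give the standard exact sequences
\begin{equation}\label{eq:Euler}
\pi^H_{n+k}\OO\xrightarrow{\ \tr\ }\pi^G_{n+k\sigma}\OO\xrightarrow{\ a\ }\pi^G_{n+(k-1)\sigma}\OO\xrightarrow{\ \res\ }\pi^H_{n+k-1}\OO.
\end{equation}
We call the elements in the image of the first map \emph{transfers}. In degree \(n+k\sigma\), we have \(\res\tr=1+(-1)^k\gamma\).

Since \(\underline\pi_0\MUG\) is the constant Mackey functor, the ring \(\pi_\star^G\OO\) is commutative up to sign, and
\begin{equation}\label{eq:Two}
2x=\tr(\res x),\qquad 2a=0.
\end{equation}

\begin{lemma}\label{lem:Gap}
If \(n+k\equiv-1,-2,-3\pmod{128}\), then every element of \(\pi^G_{n+k\sigma}\OO\) is divisible by \(a\), and no non-zero element is annihilated by \(a\).
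\end{lemma}
\begin{proof}
Both claims follow from \eqref{eq:Euler}, since \(\pi^H_{n+k}\OO=0\).
\end{proof}

We use divisibility in the gap below \(128\) and injectivity in the gap below \(256\).

\begin{proposition}\label{prop:Divide}
Every element of \(\pi_{126}\Omega\) has the form \(a^2w\) with \(w\in\pi^G_{126+2\sigma}\OO\).
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:Gap} in degree \(126\) and then in degree \(126+\sigma\).
\end{proof}

\begin{proposition}\label{prop:Inject}
Let \(y\in\pi^G_{252+4\sigma}\OO\). If \(a^4y\) is a transfer, then so is \(y\).
\end{proposition}
\begin{proof}
Suppose that \(a^4y=\tr(v)\) with \(v\in\pi^H_{252}\OO\). Since \(a\) restricts to zero, we have \((1+\gamma)v=0\). By Corollary~\ref{cor:HFixed}(3), we can write \(v=(1-\gamma)v'\), and so
\[
a^4y=\tr(v')-\tr(\gamma v')=0.
\]
Lemma~\ref{lem:Gap}, applied in degrees \(252+\sigma\), \(252+2\sigma\), and \(252+3\sigma\), now shows in turn that \(a^3y\), \(a^2y\), and \(ay\) are zero. By \eqref{eq:Euler}, the class \(y\) is a transfer.
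\end{proof}

\subsection{Identifying products via the underlying homotopy}
It remains to find a multiplicative invariant which vanishes on transfers. Let \(A=\pi_\ast^u\MUG\).

\begin{notation}
For \(K=G\) or \(K=H\), let \(\chi_K\) be the quotient map from \(A\) which kills \(2\) and all elements \(gf-f\) with \(g\in K\) and \(f\in A\). The group \(K\) permutes the variables \(\gamma^ir_j\) up to sign, and the target of \(\chi_K\) is a polynomial ring over \(\F_2\) with one generator for each orbit.
\end{notation}

If \(g\) generates \(K\), then \(g\) reverses the orientation of \(\rho_K\). The \(K\)-module \(\pi^u_{k\rho_K}\MUG\) is therefore the degree \(k|K|\) part of \(A\), with the generator acting by \(\tilde g=(-1)^kg\).

\begin{lemma}\label{lem:Invariants}
Let \(f\in A\) have degree \(k|K|\) and be fixed by \(\tilde g\). Then \(\chi_K(f)=0\) if and only if \(f=(1+\tilde g)f'\) for some \(f'\) fixed by \(g^2\).
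\end{lemma}
\begin{proof}
Call the elements \((1+\tilde g)f'\) with \(g^2f'=f'\) traces. They are killed by \(\chi_K\).

The action permutes the monomials up to sign, so \(f\) is a linear combination of signed orbit sums. If an orbit has more than one element, then its stabilizer is contained in \(\langle g^2\rangle\). An invariant orbit sum is then \((1+\tilde g)\) applied to the sum over a \(\langle g^2\rangle\)-orbit, so it is a trace.

The remaining monomials \(\mu\) are those whose exponents are constant on each \(K\)-orbit of variables. The product of the variables in the orbit of \(\gamma^ir_j\) has degree \(j|K|\), and \(g\) multiplies it by \((-1)^j\). Hence each such \(\mu\) is fixed by \(\tilde g\), and \(2\mu\) is a trace. Modulo traces, \(f\) is therefore a sum of distinct monomials \(\mu\). Since \(\chi_K\) sends these to distinct monomials, \(\chi_K(f)=0\) only if the sum is empty.
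\end{proof}

The map \(\chi_G\) extends to a ring homomorphism
\[
\chi\colon\pi_\ast^u\OO=A[(D^u)^{-1}]\to\F_2[t_1,t_2,\dots][\chi_G(D^u)^{-1}],\qquad \gamma^ir_j\mapsto t_j.
\]
In the target, a product of non-zero elements is non-zero. For \(x\in\pi^G_{n+k\sigma}\OO\), we write \(\chi(x)\) for \(\chi(x^u)\). This is multiplicative, and it vanishes on transfers. There is a partial converse.

\begin{lemma}\label{lem:Converse}
Let \(x\in\pi^G_{n+k\sigma}\OO\), where \(n+k=128\) and \(k\) is even. If \(\chi(x)=0\), then \(x\) is the sum of a transfer and a multiple of \(a\).
\end{lemma}
\begin{proof}
Since \(k\sigma\) is orientable, \(x^u\) is \(G\)-invariant. So is \((D^u)^2\), which has degree \(16\cdot 19\). For large \(N\), the element \((D^u)^{2N}x^u\) lies in \(A\), has degree divisible by \(16\), and is killed by \(\chi_G\). Applying Lemma~\ref{lem:Invariants} and dividing by \((D^u)^{2N}\), we find that
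\[
x^u=(1+\gamma)f,\qquad f\in(\pi^u_{128}\OO)^H.
\]
By Corollary~\ref{cor:HFixed}(2), we have \(f=y^u\) for some \(y\in\pi^H_{128}\OO\). The class \(\res(x-\tr y)\) has zero underlying class, so it is zero by the same corollary. By \eqref{eq:Euler}, the class \(x-\tr y\) is a multiple of \(a\).
\end{proof}

\begin{proposition}\label{prop:NonZero}
If \(w\in\pi^G_{126+2\sigma}\OO\) and \(a^2w\) has filtration exactly \(2\), then \(\chi(w)\neq 0\).
\end{proposition}
\begin{proof}
Suppose that \(\chi(w)=0\). Since \(a\) annihilates transfers, Lemma~\ref{lem:Converse} shows that \(a^2w\) is a multiple of \(a^3\). The \(2\)-skeleton \(EG^{(2)}\) is a free \(G\)-complex of dimension \(2\), and the space underlying \(S^{3\sigma}\) is \(2\)-connected. The composite
\[
EG^{(2)}_+\to S^0\xrightarrow{\ a^3\ }S^{3\sigma}
\]
is therefore equivariantly null. So every multiple of \(a^3\) has filtration at least \(3\), a contradiction.
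\end{proof}

\begin{theorem}\label{thm:Product}
If \(x,x'\in\pi_{126}\Omega\) both have filtration exactly \(2\), then \(xx'\) is not a transfer. In particular, it is not in \(2\,\pi_{252}\Omega\).
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:Divide}, we can write \(x=a^2w\) and \(x'=a^2w'\). By Proposition~\ref{prop:NonZero},
\[
\chi(ww')=\chi(w)\chi(w')\neq 0,
\]
so \(ww'\) is not a transfer. By Proposition~\ref{prop:Inject}, neither is \(xx'=\pm a^4ww'\). The last claim follows from \eqref{eq:Two}.
\end{proof}

\begin{remark}
This product is hidden in the homotopy fixed point spectral sequence as well. There \(a^2\) is represented by the Euler class of \(2\sigma\), which is four times a generator of \(H^2(C_8;\Z)\cong\Z/8\) and so squares to zero.
\end{remark}

\section{Application to the Kervaire classes}

\subsection{The square of \texorpdfstring{\(\theta_6\)}{theta 6}}
The results about the sphere now follow by naturality.

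\begin{theorem}\label{thm:Main}
If \(\theta_6,\theta_6'\in\pi_{126}S^0\) have Kervaire invariant one, then \(\theta_6\theta_6'\) is not divisible by \(2\), either in \(\pi_{252}S^0\) or in \(\pi_{252}\Omega\). In particular, it is non-zero in both groups.
\end{theorem}
\begin{proof}
The unit \(\pi_\ast S^0\to\pi_\ast\Omega\) is a ring homomorphism. By Theorem~\ref{thm:Detection}, the images of both classes have filtration exactly \(2\), so Theorem~\ref{thm:Product} applies.
\end{proof}

\begin{corollary}
There is a homomorphism \(\phi\colon\pi_{252}S^0\to\Z/2\) such that \(\phi(x^2)\) is the Kervaire invariant of \(x\) for all \(x\in\pi_{126}S^0\).
\end{corollary}
\begin{proof}
Squaring defines a homomorphism \(\pi_{126}S^0\to(\pi_{252}S^0)/2\). By Theorem~\ref{thm:Main}, the Kervaire invariant vanishes on its kernel, and so defines a linear functional on its image. Extend this functional to the whole \(\F_2\)-vector space.
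\end{proof}

\begin{corollary}
If \(M\) and \(N\) are closed framed \(126\)-manifolds of Kervaire invariant one, then \(M\times N\) is framed bordant to a homotopy sphere whose class in \(\Theta_{252}\) is not divisible by \(2\).
\end{corollary}
\begin{proof}
We have \(bP_{253}=0\) and \(\pi_{252}SO=0\), and every closed framed \(252\)-manifold is framed bordant to a homotopy sphere. Hence \(\Theta_{252}\cong\pi_{252}S^0\) \cite{KM}.
\end{proof}

\subsection{The inductive approach in \texorpdfstring{\(\Omega\)}{Omega}}
We finish by showing that \(\theta_5^2\), \(2\theta_6\), and \(\theta_6^3\) vanish in \(\Omega\). The first step is to bound the powers of the Euler class.

\begin{lemma}\label{lem:Nilpotence}
The class \(a^2\) annihilates \(\pi_{252}\Omega\), and \(a^6=0\) in \(\pi_\star^G\OO\).
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:Units}, multiplication by suitable units carries both \(\pi_{252}\Omega\) and \(a^4\) into \(\pi_{-4}\Omega\). It therefore suffices to show that \(a^2\) annihilates \(\pi^G_{-4}X\) for each \(X=S^{-N\rho_G}\wedge\MUG\). Since \(2a=0\), this will follow if every element of order \(2\) in \(\pi^G_{-4-\sigma}X\) is a transfer.

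A slice summand induced from \(K\subset H\) contributes its \(\pi^K_{i-1}\) to degree \(i-\sigma\). By Lemma~\ref{lem:Cells}, these summands contribute nothing to degree \(-3-\sigma\), and they contribute to degree \(-4-\sigma\) only in the \((-8)\)-slice.

A summand \(\HZ\wedge S^{-n\rho_G}\) contributes to neither degree if \(n\leq 0\). For \(n>0\), formula \eqref{eq:Orbit} identifies its two contributions with \(\tilde H^{2-n}\) and \(\tilde H^{3-n}\) of \(S(n\bar\rho_G-\sigma)/G\). This space is connected and has \(H^1=0\), so only \(H^2\) for \(n=1\) remains. That orbit space is a rational homology \(5\)-sphere. Its fundamental group is the quotient of \(G\) by the subgroup generated by the stabilizers, namely \(G/C_2\). Hence its \(H^2\) is \(\Z/4\).

Thus both \(\pi^G_{-4-\sigma}X\) and \(\pi^H_{-5}X\) come entirely from the \((-8)\)-slice, and no differential enters either degree. By connectivity, a differential leaving either degree must land in the \((-6)\)-slice. That slice is induced from \(C_2\), so restriction to \(C_2\) is injective on its homotopy. Since \(\pi^{C_2}_{-5}P^{-8}_{-8}X=0\) by Lemma~\ref{lem:Cells}, these differentials vanish.

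The two groups, and the transfer between them, are therefore those of the \((-8)\)-slice. On the induced summands the transfer is onto. On the summands \(\Z/4\), an element of order \(2\) is divisible by \(2\), so it is a transfer by \eqref{eq:Two}.
\end{proof}

This lets us test the vanishing of \(\theta_5^2\) after restriction to \(H\).

\begin{lemma}\label{lem:Restriction}
The map \(\res\colon\pi^G_{124}\OO\to\pi^H_{124}\OO\) is injective.
\end{lemma}
\begin{proof}
Let \(x\) be in the kernel. By \eqref{eq:Euler} and three applications of Lemma~\ref{lem:Gap}, we have \(x=a^4v\) with \(v\in\pi^G_{124+4\sigma}\OO\).

Choose a \(\theta_6\), which exists by \cite{LWX}, and write its image as \(a^2w\) with \(\chi(w)\neq 0\). Then
\[
a^2wv\in\pi^G_{250+4\sigma}\OO\cong\pi_{-2}\Omega=0.
\]
Lemma~\ref{lem:Gap} in degree \(250+5\sigma\) gives \(awv=0\), so \(wv\) is a transfer. Hence \(\chi(w)\chi(v)=0\), and so \(\chi(v)=0\). By Lemma~\ref{lem:Converse}, we can write \(x=a^5v'\) with \(v'\in\pi^G_{124+5\sigma}\OO\).

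The class \(\res v'\in\pi^H_{129}\OO\) is annihilated by \(1+\gamma\). By Corollary~\ref{cor:HFixed}(3), it is \((1-\gamma)y=\res\tr y\) for some \(y\). Then \(v'-\tr y\) is a multiple of \(a\), so \(x\) is a multiple of \(a^6\), which is zero.
\end{proof}

For the group \(H\), we compare with the \(32\)-periodic theory obtained by inverting \(D_H\). No torsion is lost in the degrees that we need.

\begin{lemma}\label{lem:Localize}
For every \(k\), multiplication by \(D_H\) is injective on the torsion subgroup of \(\pi^H_{k\rho_H+124}\OO\).
\end{lemma}
\begin{proof}
Using the unit in \(\pi^H_{128}\OO\) and passing to a colimit, we reduce to the torsion subgroups of the groups \(\pi^H_{(k+1)\rho_H-4}\MUG\). By Proposition~\ref{prop:Range}(2), both this group and \(R_k=\pi^H_{k\rho_H}\MUG\) can be computed in the \(4k\)-slice. As an \(H\)-spectrum, that slice is a wedge of copies of \(\HZ\wedge S^{k\rho_H}\) and of summands induced from \(C_2\). By Lemma~\ref{lem:Cells}, each summand of the first kind contributes \(\Z/2\) in degree \((k+1)\rho_H-4\), and the induced summands contribute no torsion.

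Let \(z\) generate \(\pi^H_{\rho_H-4}\MUG\cong\Z/2\). A class \(y\in R_k\) has a coordinate in \(\Z_{(2)}\) on each summand of the first kind. Considering the map that \(y\colon S^{k\rho_H}\wedge\MUG\to\MUG\) induces on \(4k\)-slices, we see that the coordinates of the torsion class \(zy\) are the reductions of these modulo \(2\). So the torsion subgroup is \(zR_k\), and \(zy=0\) exactly when all of these coordinates of \(y\) are even. In the permutation module \(\pi^u_{k\rho_H}\MUG\), this says that \(y^u\) has the form \((1+\tilde g)f'\) with \(f'\) fixed by \(C_2\). By Lemma~\ref{lem:Invariants},
\[
zy=0\quad\text{if and only if}\quad\chi_H(y^u)=0.
\]
The target of \(\chi_H\) is a domain, so it remains to show that \(\chi_H\) kills neither factor of \(D_H=\dbar_1^H\cdot N_{C_2}^H\dbar_2^{C_2}\).

As an \(H\)-spectrum, \(\MUG\) is \(\MUH\wedge\MUH\), and the multiplication retracts it onto \(\MUH\). For each factor, it is thus enough to find an \(H\)-invariant ring homomorphism from \(\pi_\ast^u\MUH\) to an \(\F_2\)-algebra which does not kill it. For \(\dbar_1^H\), send every polynomial generator to \(1\in\F_2\).

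For the other factor, we use the \(H\)-equivariant homotopy ring map of Hahn--Shi from \(\MUH\) to the Lubin--Tate spectrum \(E_2\) of the height \(2\) Honda formal group over \(\F_4\) \cite{HahnShi}. Follow it by the reduction \(\pi_\ast E_2\to\F_4[u^{\pm1}]\), where \(H\) acts trivially. The class underlying \(\dbar_2^{C_2}\) is a polynomial generator of \(\pi_\ast MU_{(2)}\) in degree \(6\), so it is congruent to \(v_2\) modulo \((2,v_1)\). It therefore maps to a unit, and so does the class underlying its norm.
\end{proof}

\begin{theorem}
For all choices of \(\theta_5\) and \(\theta_6\), the classes \(\theta_5^2\), \(2\theta_6\), and \(\theta_6^3\) map to zero in \(\pi_\ast\Omega\), while \(\theta_6^2\) does not.
\end{theorem}
\begin{proof}
The last claim is part of Theorem~\ref{thm:Main}. Write the image of \(\theta_6\) as \(a^2w\). Then \(2\theta_6=0\) by \eqref{eq:Two}, and \(\theta_6^3=\pm wa^2\theta_6^2=0\) by Lemma~\ref{lem:Nilpotence}.

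By Propositions~\ref{prop:Units} and~\ref{prop:Range}(1),
\[
\pi^H_{62}D_H^{-1}\MUH\cong\pi^H_{-2}D_H^{-1}\MUH=0.
\]
A power of \(D_H\) therefore annihilates the image of \(\theta_5\) in \(\pi^H_{62}\MUH\), and hence also its image in \(\pi^H_{62}\OO\). So \(\res(\theta_5^2)\) is a torsion element of \(\pi^H_{124}\OO\) which is annihilated by a power of \(D_H\). It is zero by Lemma~\ref{lem:Localize}, and Lemma~\ref{lem:Restriction} then shows that \(\theta_5^2=0\) in \(\pi_{124}\Omega\).
\end{proof}

\end{document}
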